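\documentclass[12pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsthm,amsmath}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}

\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\D{\mathbb{D}}
\def\cF{\mathcal{F}}
\def\cV{\mathcal{V}}
\def\cR{\mathcal{R}}
\def\cK{\mathcal{K}}
\def\We{\mathrm{We}}
\def\Im{\mathop{\rm Im}\nolimits}
\DeclareMathOperator{\sn}{sn}
\DeclareMathOperator{\cn}{cn}
\DeclareMathOperator{\dn}{dn}

\begin{document}

\begin{center}
{\LARGE \bf The capillary Neumann problem:\\[3mm] uniqueness of the Crapper and Kinnersley waves}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
Consider a harmonic function $\tau$ with the boundary condition
$$-\frac{\partial \tau}{\partial y}=a\,e^{\tau}-b\,e^{-\tau}\qquad\text{on }\{y=0\},\qquad b>0,$$
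defined either on the upper half-plane, or on a strip $\{0<y<d\}$ with $\tau_y=0$ on $\{y=d\}$. We find all such functions that are bounded. It follows that a steady, planar, irrotational pure capillary wave whose speed lies between two positive constants is a uniform flow, a Crapper wave (in infinite depth) or a Kinnersley wave (over a flat bed). No periodicity, symmetry, monotonicity or decay is assumed. We also find all steady planar bubbles in a purely circulating flow, and show that those with Weber number at most $3$ are round.
\end{abstract}

\section{Introduction}

Water waves driven by surface tension alone are governed by a nonlinear Neumann problem, which originates in the following question.

Consider a steady, planar, irrotational flow of an ideal fluid without gravity, either of infinite depth or over a flat bed. \emph{Which shapes can its free surface take?}

The complex potential $w=x+iy$ of the flow maps the fluid conformally onto a half-plane or a strip. If we write the speed of the fluid as $e^{-\tau}$, Bernoulli's law leads in infinite depth to the problem
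$$
\left\{\begin{array}{lll}
\Delta \tau=0&\quad&\text{in }\C_+=\{x+iy:\ y>0\},\\[2mm]
-\tau_y=a\,e^{\tau}-b\,e^{-\tau}&&\text{on }\R,
\end{array}\right.\qquad (P)
$$
and in finite depth to
$$
\left\{\begin{array}{lll}
\Delta \tau=0&\quad&\text{in }\{x+iy:\ 0<y<d\},\\[2mm]
-\tau_y=a\,e^{\tau}-b\,e^{-\tau}&&\text{on }\R,\\[2mm]
\tau_y=0&&\text{on }\R+id.
\end{array}\right.\qquad (F)
$$
Here $a,b$ are real constants, and $b>0$ in the physical problem. Solutions are always taken to be $C^1$ up to the boundary.

In 1957 Crapper \cite{Cra} discovered a family of explicit periodic solutions of $(P)$. In 1976 Kinnersley \cite{Kin} found its counterpart for $(F)$ in terms of elliptic functions. To the best of our knowledge it has remained open whether there are other waves, even periodic ones. Okamoto and Sh\=oji showed that no secondary branch bifurcates from Crapper's family (see \cite{OkSh}). The closest global result that we know is due to Okamoto \cite{Oka}, who proved that a wave belongs to Crapper's family if:
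\begin{enumerate}
\item The depth is infinite.
\item The wave is periodic, and symmetric about a crest.
\item The solution satisfies a sign condition between a crest and the next trough.
\end{enumerate}
For waves that are asymptotically flat, nonexistence was proved by Ifrim and Tataru \cite{IfTa} in infinite depth, and by Ifrim, Pineau, Tataru and Taylor \cite{IPTT} in finite depth. We know of no global uniqueness theorem for Kinnersley's waves.

Problem $(P)$ also appears in two other settings. Bryan and Vogelius \cite{BrVo} found explicit solutions of the corrosion model $\partial_\nu u=\mu\sinh u$ for harmonic functions on the disk. Crowdy \cite{Cro1} and Wegmann and Crowdy \cite{WeCr} found explicit non-circular bubbles held in equilibrium by a circulating flow. They conjectured that the circle is the only equilibrium until the first of these families bifurcates from it, which happens at Weber number $3$. Niebel \cite{Nie} proved this rigidity for small Weber numbers.

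The purpose of this paper is to show that all these lists of explicit solutions are complete.

In Theorem \ref{deep} we classify, for $ab\neq0$, the solutions of $(P)$ that are bounded from below. In Theorem \ref{finite} we classify the bounded solutions of $(F)$. Together they give Corollary \ref{waves}: a non-uniform wave whose speed stays between two positive constants is one of those of Crapper or Kinnersley. Thus the three hypotheses listed above can all be dropped. In particular, there are no asymmetric, quasi-periodic, solitary or front-like waves in this class. Corollary \ref{disk} gives all the solutions of the corrosion model. Corollary \ref{bubbles} gives all the bubbles, and proves the conjecture of Crowdy and Wegmann. Classifications of the same kind were obtained for the Benjamin--Ono and Peierls--Nabarro boundary conditions in \cite{AmTo,Tol}.

Our plan comes from the work of G\'alvez, Jim\'enez and Mira \cite{GJM} on the geometric Neumann problem for the Liouville equation (see also \cite{GaMi}). For $b=0$, problem $(P)$ is the flat case of theirs. They read the boundary condition as the statement that a developing map sends each boundary arc into a circle, use an a priori bound to exclude essential singularities, and recover the solution from a Schwarzian derivative that is real on the boundary.

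When $ab\neq0$ the free surface is not a circle, so the obvious developing map is of no use. We show that a solution of $(P)$ carries instead \emph{two} auxiliary developing maps with circular boundary values. They define metrics of curvature $-1$ with the same zeros. An argument of the type used by Heins \cite{Hei} for Blaschke products (see also \cite{Ivr}) shows that the two metrics coincide, and this forces their Schwarzian derivative to be constant. In finite depth we attach one circle to the surface and one to the bed, and study their relative position as a function of a spectral parameter.

Some other tools are also borrowed. The linear system of Lemma \ref{linear} is equivalent to the Riccati equation used in \cite{Tan,Cro2,WeCr} to continue capillary flows analytically. The matrix $M$ of Section \ref{sfinite} is a version of Sklyanin's transfer matrix \cite{Skl}. Polynomial Killing fields and their commuting flows are standard in surface theory \cite{PiSt,KiSm}. The device of maximizing a function over a compact family invariant under integrable flows appears in \cite{MPR}.

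Section \ref{smodels} describes the explicit solutions, and Section \ref{sprel} collects preliminary facts. Theorems \ref{deep} and \ref{finite} are stated and proved in Sections \ref{sdeep} and \ref{sfinite}. Section \ref{sappl} contains the three corollaries.

\section{The model solutions}\label{smodels}

Here we write down the solutions that will appear in the classification, and identify the flows that they represent.

Throughout the paper, $\theta$ is a harmonic conjugate of $\tau$, and
$$f=\tau+i\theta,\qquad g=e^f.$$
Since $\theta_x=-\tau_y$, the nonlinear boundary condition can be written as
\begin{equation}\label{bc}
\theta_x=a\,e^{\tau}-b\,e^{-\tau}\qquad\text{on }\R.
\end{equation}

\subsection{Analytic description}

\begin{definition}\label{defP}
Let $ab\ne0$. For $\rho>0$ put $m_1=b/\rho$, $m_2=a\rho$ and $\gamma=m_1-m_2$. A \emph{model solution} of $(P)$ is a function $\tau$ that has, after a real translation of $w$, one of the following forms:
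\begin{enumerate}
\item[(i)] $e^\tau=\rho\, e^{\gamma y}$.
\item[(ii)] $\displaystyle e^\tau=\rho\, e^{\gamma y}\,\frac{1-q^2}{1-p^2}\left|\frac{1-p\,e^{i\kappa w}}{1-q\,e^{i\kappa w}}\right|^2$, where $\kappa>0$ and $p,q\in(-1,1)\setminus\{0\}$ satisfy
\begin{equation}\label{pq}
\frac{m_1q}{1-q^2}+\frac{m_2p}{1-p^2}=0,\qquad
m_1\frac{1+q^2}{1-q^2}+m_2\frac{1+p^2}{1-p^2}=\kappa .
\end{equation}
\item[(iii)] $\displaystyle e^\tau=\rho\, e^{\gamma y}\,\frac qp\left|\frac{w+ip}{w+iq}\right|^2$, where $p,q>0$ satisfy
\begin{equation}\label{pq2}
\frac{m_1}{q}+\frac{m_2}{p}=0,\qquad m_1q+m_2p=2.
\end{equation}
\end{enumerate}
\end{definition}

We say that two maps $B_1,B_2:\C_+\to\D$ form an \emph{elementary pair} in either of two cases: $B_j=\psi_j(e^{i\kappa w})$ for a common $\kappa>0$ and automorphisms $\psi_j$ of the unit disk $\D$, or both $B_j$ are M\"obius transformations of $\C_+$ onto $\D$.

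\begin{lemma}\label{modelP}
If an elementary pair satisfies
\begin{equation}\label{rel}
\frac{m_1}{|B_1'|}+\frac{m_2}{|B_2'|}=1\qquad\text{on }\R,
\end{equation}
then $e^\tau=\rho\, e^{\gamma y}|B_1'/B_2'|$ defines a model solution. Every model solution solves $(P)$.
\end{lemma}

\begin{proof}
For a pair of the first kind we have $|\psi_1'(\zeta)|=(1-|q|^2)/|1-q\zeta|^2$ and $|\psi_2'(\zeta)|=(1-|p|^2)/|1-p\zeta|^2$ with $p,q\in\D$. So \eqref{rel} means that
$$m_1\frac{|1-q\zeta|^2}{1-|q|^2}+m_2\frac{|1-p\zeta|^2}{1-|p|^2}=\kappa\qquad\text{for }|\zeta|=1.$$
Compare Fourier coefficients. Either $p=q=0$, which gives type (i), or $p/q$ is real and nonzero. In the latter case a translation makes $p$ and $q$ real, and \eqref{rel} is equivalent to \eqref{pq}.

For a pair of the second kind, $|B_1'|=2q/|w-x_1+iq|^2$ and $|B_2'|=2p/|w-x_2+ip|^2$ with $p,q>0$ and $x_1,x_2\in\R$. Then \eqref{rel} is equivalent to \eqref{pq2} together with $x_1=x_2$.

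This proves the first assertion, and shows that all the functions of types (ii) and (iii) come from elementary pairs. Since $B_j$ runs along the unit circle in the positive direction, $\partial_x\arg B_j'=|B_j'|$ on $\R$. Hence $-\tau_y=|B_1'|-|B_2'|-\gamma$ there. By \eqref{rel},
$$ae^\tau=m_2\frac{|B_1'|}{|B_2'|}=|B_1'|-m_1,\qquad be^{-\tau}=m_1\frac{|B_2'|}{|B_1'|}=|B_2'|-m_2,$$
and the boundary condition follows. For type (i) it is immediate.
\end{proof}

For the strip we need the Jacobi elliptic functions, whose second argument will be the modulus, and the complete elliptic integral $K$.

\begin{definition}\label{defF}
Let $a,b>0$. A \emph{model solution} of $(F)$ is either the constant $\frac12\log(b/a)$ or, after a real translation of $w$, a function given by
\begin{equation}\label{kin}
e^\tau=\frac1r\sqrt{\frac ba}\;\Big|\dn\big(\beta(w-id),\sqrt{1-r^2}\,\big)\Big|^2,
\qquad 0<r<1,\quad 0<\beta d<K(r),
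\end{equation}
whose parameters satisfy
\begin{equation}\label{disp}
\sqrt{ab}=\beta\, r\,\sn(2\beta d,r).
\end{equation}
\end{definition}

\begin{lemma}\label{modelF}
The function \eqref{kin} solves $(F)$ if and only if \eqref{disp} holds.
\end{lemma}

\begin{proof}
After adding a constant to $\tau$ we may assume that $a=b$, and take $g=\dn^2/r$. The inequality $\beta d<K(r)$ says exactly that $g$ has no zeros or poles in the closed strip. As $g>0$ on $\R+id$, we have $\tau_y=0$ on that line.

The differential equation of $\dn$ gives
\begin{equation}\label{pend}
f''=-\omega^2\sinh f,\qquad \omega^2=4\beta^2r,
\end{equation}
and $f'^2+2\omega^2\cosh f$ is a real constant. Taking imaginary parts,
$$\theta_{xx}=-\omega^2\cosh\tau\sin\theta,\qquad \tau_x\theta_x=-\omega^2\sinh\tau\sin\theta .$$
Thus $\theta_{xx}\sinh\tau=\tau_x\theta_x\cosh\tau$, and by analyticity $\theta_x/\sinh\tau$ is constant on $\R$.

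To find the constant, let $s,c,\delta$ be the values of $\sn,\cn,\dn$ at $(\beta d,r)$. By Jacobi's imaginary transformation, at $w=0$ we have
$$\theta_x=2\beta(1-r^2)\frac{s}{c\,\delta},\qquad
2\sinh\tau=\frac{\delta^2}{rc^2}-\frac{rc^2}{\delta^2}=\frac{(1-r^2)(1-r^2s^4)}{rc^2\delta^2}\ne0.$$
By the duplication formula, the quotient of these numbers is $\beta r\sn(2\beta d,r)$.
\end{proof}

\subsection{Hydrodynamic description}\label{hydro}

Take a fluid of density $1$ and surface tension $T>0$. On a free surface, Bernoulli's law reads
\begin{equation}\label{bern}
\tfrac12|\mathbf u|^2+T\cK=c,
\end{equation}
where $\mathbf u$ is the velocity, $c$ is a constant, and $\cK$ is the curvature of the surface, counted as positive where the fluid region is convex.

\begin{definition}\label{defwave}
Let $\Omega\subset\C$ be a domain bounded either by one smooth properly embedded copy of $\R$ (the surface), or by such a curve and a straight line disjoint from it (the bed). A \emph{steady capillary wave} is an incompressible irrotational flow, smooth on $\overline\Omega$ and tangent to $\partial\Omega$, that satisfies \eqref{bern} on the surface and
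$$0<\inf|\mathbf u|\le\sup|\mathbf u|<\infty .$$
\end{definition}

Let $w$ be the complex potential of such a flow. The metric $|dw|=|\mathbf u||dz|$ on the simply connected surface $\overline\Omega$ is flat and complete, and has geodesic boundary. So, after changing its sign and adding a constant if necessary, $w$ maps $\Omega$ conformally onto $\C_+$ or onto a strip $\{0<y<d\}$, and sends the surface to $\R$.

Put $g=dz/dw=e^{\tau+i\theta}$. Then $|\mathbf u|=e^{-\tau}$, we have $\cK=\theta_xe^{-\tau}$ on the surface, and $\theta$ is constant on the bed. Hence $\tau$ is a bounded solution of $(P)$ or $(F)$, with $a=c/T$ and $b=1/(2T)$. It determines $\Omega$ up to a rigid motion.

A model solution of $(P)$ is bounded exactly when $\gamma=0$. If $b>0$, this means that $m_1=m_2=\sqrt{ab}$. Then \eqref{pq2} has no solutions, and \eqref{pq} gives $q=-p$. Integrating $g$ we obtain
\begin{equation}\label{crap}
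z=\sqrt{\frac ba}\left(w-\frac{4i}{\kappa\,(1+p\,e^{i\kappa w})}\right),\qquad \kappa=2\sqrt{ab}\;\frac{1+p^2}{1-p^2}.
\end{equation}
These are the \emph{Crapper waves}. The non-constant model solutions of $(F)$ are the \emph{Kinnersley waves} over a flat bed, that is, the halves of the symmetric fluid sheets of \cite{Kin}. Model solutions with $\gamma>0$ will appear in Section \ref{sappl} as flows around a bubble.

\section{Preliminaries}\label{sprel}

We use the classical relation between the Liouville equation and complex analysis in the following form (see \cite[Section 3]{GJM}). If $B$ is a non-constant holomorphic map into $\D$, then $\Lambda=2|B'|/(1-|B|^2)$ satisfies $\Delta\log\Lambda=\Lambda^2$ away from its zeros. The function $\Lambda$ determines its developing map $B$ up to an automorphism of $\D$. The Schwarzian derivative $\{B,w\}$ determines $B$ up to a M\"obius transformation, and it is real along any real interval that $B$ maps regularly into a circle.

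The next lemma converts \eqref{bc} into a statement about circles.

\begin{lemma}\label{linear}
Let $\tau$ solve $(P)$. The system
\begin{equation}\label{sys}
\Psi_1'=ia\,g\,\Psi_2,\qquad \Psi_2'=ib\,g^{-1}\Psi_1
\end{equation}
has a solution that is holomorphic in $\C_+$, is $C^1$ up to $\R$, and satisfies
\begin{equation}\label{unimod}
|\Psi_1|=|\Psi_2|=1,\qquad \Psi_1=e^{i\theta}\Psi_2\qquad\text{on }\R.
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{bc} there are real functions $\varphi_1,\varphi_2$ on $\R$ with $\varphi_1'=ae^\tau$, $\varphi_2'=be^{-\tau}$ and $\varphi_1-\varphi_2=\theta$. Then $(e^{i\varphi_1},e^{i\varphi_2})$ solves \eqref{sys} along $\R$. The system is linear, and its coefficients are holomorphic in $\C_+$ and continuous up to $\R$. So this solution extends to the closed half-plane.
\end{proof}

We write $D_R^+=\{w\in\C_+:|w|<R\}$, and we let $C$ denote constants that may change from line to line.

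\begin{lemma}\label{PL}
Let $u\ge0$ be subharmonic in $\C_+$, continuous up to $\R$, and zero on $\R$. If $\int_{D_R^+}u=O(R^3)$ as $R\to\infty$, then $u\le C(1+|w|)$. If $\int_{D_R^+}u=o(R^3)$, then $u=0$.
\end{lemma}

\begin{proof}
The extension of $u$ by zero is subharmonic in $\C$. Hence $u\le(\pi R^2)^{-1}\int_{D_{2R}^+}u$ on $D_R^+$. This gives the first assertion. In the second case $u=o(|w|)$, and the Phragm\'en--Lindel\"of theorem applies.
\end{proof}

\begin{lemma}\label{herg}
Let $\tau$ be harmonic in $\C_+$ and $C^1$ up to $\R$, with $\tau\ge-C_0$. Then $\tau=\gamma y+\tau_0$ for some $\gamma\ge0$, and the following hold.
\begin{enumerate}
\item[(i)] $\int_{D_R^+}|\tau_0|=o(R^3)$ as $R\to\infty$.
\item[(ii)] $|f'|\le(\tau+C_0)/y$. Also, $\tau_0(iy)=o(y)$ and $f'(iy)\to-i\gamma$ as $y\to\infty$.
\item[(iii)] $\inf_{\R}|\tau_y-\gamma|=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
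By the Herglotz representation, $\tau=\gamma y+\tau_0$, where $\gamma\geq0$ and $\tau_0+C_0$ is the Poisson integral of a function $v\ge0$ with $\int v(t)(1+t^2)^{-1}dt<\infty$. The Poisson kernel with pole $t$ has integral at most $CR^3/(R^2+t^2)$ over $D_R^+$. So dominated convergence gives (i), and in the same way $\tau_0(iy)=o(y)$.

A nonnegative harmonic function $u$ on $\C_+$ satisfies $|\nabla u|\le u/y$. Applying this to $\tau+C_0$ and to $\tau_0+C_0$ gives the rest of (ii).

Suppose that (iii) fails. Then $\pm\partial_y\tau_0\ge\varepsilon>0$ on $\R$ for a fixed choice of sign, so $\pm\tau_0(x,|y|)-\varepsilon|y|$ is subharmonic in $\C$. By (i), its mean over $\{|w|<R\}$ tends to $-\infty$. This contradicts the sub-mean value inequality at $0$.
\end{proof}

\section{Infinite depth: proof of Theorem \ref{deep}}\label{sdeep}

In the half-plane a one-sided bound is enough for the classification. Physically, it is an upper bound on the speed.

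\begin{theorem}\label{deep}
Let $ab\ne0$. Every solution of $(P)$ that is bounded from below is a model solution with $\gamma\ge0$.
\end{theorem}

\begin{proof}
Write $\tau=\gamma y+\tau_0$ as in Lemma \ref{herg}. If $ab<0$, the boundary condition gives $|\tau_y|\ge2\sqrt{-ab}$ on $\R$, and so $\gamma\ge2\sqrt{-ab}$ by Lemma \ref{herg}(iii). Hence in all cases we can define real numbers
$$\delta=\sqrt{\gamma^2/4+ab},\qquad m_1=\delta+\gamma/2,\qquad m_2=\delta-\gamma/2 .$$
They satisfy $m_1-m_2=\gamma$ and $m_1m_2=ab\neq0$. With $\Psi_1,\Psi_2$ as in Lemma \ref{linear}, put
$$B_j=e^{im_jw}\,\Psi_j,\qquad g_0=e^{i\gamma w}g .$$
Then $|B_j|=1$ on $\R$, we have $|g_0|=e^{\tau_0}$, and \eqref{sys} becomes
\begin{equation}\label{sysB}
B_1'=i\,(m_1B_1+a\,g_0B_2),\qquad B_2'=i\,(m_2B_2+b\,g_0^{-1}B_1).
\end{equation}
Because $m_1m_2=ab$, this system has rank one:
\begin{equation}\label{rank}
g_0\,B_2'=\rho\,B_1',\qquad\text{where }\rho=m_2/a=b/m_1 .
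\end{equation}

\medskip
\noindent{\bf Step 1: $|B_j|\le1$ in $\C_+$.}
\medskip

The vector $\widetilde\Psi=(e^{-f/2}\Psi_1,\,e^{f/2}\Psi_2)^t$ satisfies
\begin{equation}\label{gauge}
\widetilde\Psi'=\begin{pmatrix}-f'/2&ia\\ ib&f'/2\end{pmatrix}\widetilde\Psi .
\end{equation}
Let $R\ge1$ and $w=x+iy\in D_R^+$. Join $i$ to $w$ by the polygonal path through $iR$ and $x+iR$. On its first two segments $|f'|$ is bounded independently of $R$, by Lemma \ref{herg}(ii) and Harnack's inequality. Therefore
$$\log|\widetilde\Psi(w)|\le CR+\int_y^R\frac{\tau(x+it)+C_0}{t}\,dt .$$
By Fubini's theorem, the integral of the last term over $[-R,R]\times[0,R]$ equals the integral of $\tau+C_0$ over that rectangle, which is $O(R^3)$. Since $\log|\Psi_j|\le\log|\widetilde\Psi|+|\tau|/2$, we may apply Lemma \ref{PL} to $\log^+|B_j|$. So $B_j$ is of exponential type in $\C_+$.

On the imaginary axis, \eqref{gauge} takes the form $\partial_y\widetilde\Psi=A(y)\widetilde\Psi$, where
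$$A(y)\longrightarrow\begin{pmatrix}-\gamma/2&-a\\-b&\gamma/2\end{pmatrix}\qquad\text{as }y\to\infty .$$
The limit has eigenvalues $\pm\delta$, and so $\log|\widetilde\Psi(iy)|\le\delta y+o(y)$. As $\tau(iy)=\gamma y+o(y)$, we get $\log|\Psi_j(iy)|\le m_jy+o(y)$, that is, $\log|B_j(iy)|\le o(y)$.

For $\varepsilon>0$, the Phragm\'en--Lindel\"of theorem in each quadrant now shows that $e^{i\varepsilon w}B_j$ is bounded in $\C_+$. Its modulus is then at most $1$. Letting $\varepsilon\to0$ finishes this step.

\medskip

If one of the $B_j$ is constant, so is the other by \eqref{rank}. Then $g_0$ is constant by \eqref{sysB}, and the boundary condition shows that $\tau$ is a model solution of type (i). From now on we assume that both $B_j$ are non-constant maps into $\D$.

By Schwarz reflection they extend holomorphically across $\R$, and by Hopf's lemma $B_j'/(iB_j)=|B_j'|>0$ on $\R$. So \eqref{unimod} and \eqref{sysB} give
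$$|B_1'|=m_1+ae^\tau,\qquad |B_2'|=m_2+be^{-\tau}\qquad\text{on }\R .$$
It follows that $(|B_1'|-m_1)(|B_2'|-m_2)=m_1m_2$, which is \eqref{rel}. It also follows that $e^\tau|B_2'|=\rho|B_1'|$ on $\R$, and hence $\rho>0$.

\medskip
\noindent{\bf Step 2: $B_1$ and $B_2$ are developing maps of the same metric.}
\medskip

Let $\Lambda_j=2|B_j'|/(1-|B_j|^2)$. By \eqref{rank},
$$h:=\log\frac{\Lambda_1}{\Lambda_2}=\tau_0-\log\rho+\log\frac{1-|B_2|^2}{1-|B_1|^2}.$$
In particular, $h$ is smooth in $\C_+$, also at the common zeros of the $\Lambda_j$. The Liouville equation gives $\Delta h=\Lambda_2^2\,(e^{2h}-1)$, so $|h|$ is subharmonic. Since $B_j$ maps $\R$ regularly into the unit circle, $y\Lambda_j\to1$ at every point of $\R$. Thus $h$ extends continuously by $0$ to $\R$.

By the Schwarz--Pick lemma,
$$0\le-\log(1-|B_j|^2)\le C+\log\frac{(1+|w|)^2}{y}.$$
The integral of the right-hand side over $D_R^+$ is $O(R^2\log R)$. Together with Lemma \ref{herg}(i), this gives $\int_{D_R^+}|h|=o(R^3)$. Hence $h=0$ by Lemma \ref{PL}. Consequently $B_2=\psi\circ B_1$ for an automorphism $\psi$ of $\D$.

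\medskip
\noindent{\bf Step 3: the Schwarzian derivative is constant.}
\medskip

By \eqref{rank} we have $g_0=\rho/\psi'(B_1)$. So the first equation in \eqref{sysB} becomes
$$B_1'=Q(B_1),\qquad Q(\zeta)=i\Big(m_1\zeta+m_2\frac{\psi(\zeta)}{\psi'(\zeta)}\Big).$$
Here $Q$ is a polynomial of degree at most two. Therefore $\{B_1,w\}=(QQ''-\frac12Q'^2)(B_1)$ is a constant. This constant is real, because $B_1(\R)$ lies on a circle.

If it were negative, $B_1$ would be a M\"obius transformation of $e^{cw}$ with $c>0$. Then $B_1$ would omit only two values in $\C_+$, contrary to Step 1. So $B_1$ is a M\"obius transformation of $w$, or of $e^{i\kappa w}$ for some $\kappa>0$.

As $B_1$ maps $\R$ into the unit circle and $\C_+$ into $\D$, we conclude that $B_1,B_2$ form an elementary pair. This pair satisfies \eqref{rel}, and $e^\tau=\rho\,e^{\gamma y}|B_1'/B_2'|$ by \eqref{rank}. The theorem now follows from Lemma \ref{modelP}.
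\end{proof}

\section{Finite depth: proof of Theorem \ref{finite}}\label{sfinite}

In a strip we have no control of the metrics $\Lambda_j$ on the bed. We compensate for this by letting the constants in \eqref{sys} vary.

\begin{theorem}\label{finite}
Let $b>0$, and let $\tau$ be a bounded solution of $(F)$. Then $a>0$, and $\tau$ is a model solution.
\end{theorem}

\begin{proof}
If $a\le0$, then $\tau_y>0$ on $\R$. Repeated even reflection would extend $\tau$ to a bounded non-constant subharmonic function on $\C$, which is impossible. So $a>0$. After adding a constant to $\tau$ we may assume that $a=b=\lambda>0$.

Let $\Sigma$ be the closed strip. We call $\R$ the surface and $\R+id$ the bed, and we choose $\theta$ so that it vanishes on the bed. Thus $g$ and $1/g$ are bounded in $\Sigma$, and $g>0$ on the bed.

For $k\in\C$ consider the system $\Psi'=L\Psi$, together with the matrices
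$$L=ikE,\qquad E=\begin{pmatrix}0&g\\1/g&0\end{pmatrix},\qquad
J=\begin{pmatrix}0&1\\1&0\end{pmatrix},\qquad D=\begin{pmatrix}1&0\\0&-1\end{pmatrix},$$
$$H=\lambda I-kS,\qquad S=\begin{pmatrix}0&e^{i\theta}\\e^{-i\theta}&0\end{pmatrix}.$$
We write $A^*$ for the conjugate transpose of $A$. For a matrix depending holomorphically on $k$ we put $A^\dagger(k)=A(\bar k)^*$.

\medskip
\noindent{\bf Step 1: the two boundary circles.}
\medskip

The matrix $SE={\rm diag}(e^{-\tau},e^\tau)$ is Hermitian. Hence
$$H_x+HL+L^\dagger H=k\,\big(i\lambda(E-E^*)-S_x\big),$$
and this vanishes exactly when $\theta_x=\lambda(e^\tau-e^{-\tau})$. So the boundary conditions give
\begin{equation}\label{cons}
H_x+HL+L^\dagger H=0\ \text{ on the surface},\qquad JL+L^\dagger J=0\ \text{ on the bed}.
\end{equation}

Let $\Phi(w,k)$ be a fundamental matrix of the system, entire in $k$. By \eqref{cons}, $G=\Phi^\dagger H\Phi$ is constant along the surface, and $G_0=\Phi^\dagger J\Phi$ is constant along the bed. For real $k>\lambda$, the null vectors of $G$ and $G_0$ form two circles in the projective line of solutions. We record their relative position in the matrix
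$$M(w,k)=\text{the trace-free part of }\ i\,\Phi\,G_0^{-1}G\,\Phi^{-1}.$$
It does not depend on the choice of $\Phi$, and it satisfies $M'=[L,M]$. Since $G^\dagger=G$ and $G_0^\dagger=G_0$, we have
\begin{equation}\label{skew}
HM+M^\dagger H=0\ \text{ on the surface},\qquad JM+M^\dagger J=0\ \text{ on the bed}.
\end{equation}

Conjugation by $D$ replaces $k$ by $-k$ in $L$ and $H$, and it changes the sign of $J$. So the diagonal entries of $M$ are odd in $k$ and the other two are even. Also, $M(w,0)=i\lambda J$.

At a point $w=x+id$ of the bed we may normalize $\Phi(w)=I$. Then
\begin{equation}\label{MG}
G=\Phi(x)^\dagger H(x)\Phi(x),\qquad M_{21}(w)=iG_{11},\qquad M_{12}(w)=iG_{22},
\end{equation}
where $\Phi(x)$ is obtained by integrating along a vertical segment of length $d$. It follows that $M$ is entire of exponential type in $k$, and bounded in $w\in\Sigma$ locally uniformly in $k$.

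We also need the behavior of \eqref{MG} as $k\to+\infty$. Parametrize the segment as $x+i(d-t)$, and pass to $\widetilde\Psi=(e^{-f/2}\Psi_1,e^{f/2}\Psi_2)^t$. The system becomes $\widetilde\Psi_t=(kJ+\frac i2f'D)\widetilde\Psi$, and the form $H$ becomes $-kJ+O(1)$. In an eigenbasis of $J$ the matrix $D$ is off-diagonal. So, by Volterra iteration, the transfer matrix from $t=0$ to $t=d$ is $e^{kd}\big(\frac12(I+J)+o(1)\big)$. Hence
\begin{equation}\label{asym}
G_{11}\sim-\frac{k\,e^{2kd}}{2\,g(w)},\qquad G_{22}\sim-\frac{k\,e^{2kd}\,g(w)}2\qquad\text{as }k\to+\infty .
\end{equation}

\medskip
\noindent{\bf Step 2: $M$ is a scalar multiple of a polynomial in $k$.}
\medskip

The common zeros of the entries of $M(w,\cdot)$, counted with multiplicity, do not depend on $w$. They are nonzero, they come in pairs $\pm k_j$, and by \eqref{skew} they are symmetric under conjugation. Let
$$\phi(k)=c_0\prod_j(1-k^2/k_j^2),\qquad N=M/\phi ,$$
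where the real constant $c_0\ne0$ will be fixed below. Then $N$ is entire in $k$ and is never the zero matrix. It is bounded in $w$, locally uniformly in $k$. It satisfies $N'=[L,N]$ and \eqref{skew}. In particular $\cR(k)=\det N$ does not depend on $w$.

\medskip
\noindent{\it Claim: if $k\notin\R$, then $\cR(k)\ne0$, and $N_{12},N_{21}$ have no zeros on the bed.}
\medskip

This is Weyl's classical argument. Along the bed, every solution satisfies
\begin{equation}\label{weyl}
(\Psi^*J\Psi)_x=-2\Im k\,\big(|\Psi_1|^2/g+g\,|\Psi_2|^2\big).
\end{equation}
Take solutions of norm $1$ at $x=0$ whose first component vanishes at $x=X$. By \eqref{weyl} they are bounded in $L^2(0,X)$ independently of $X$. Letting $X\to+\infty$ along a subsequence, we get a nonzero solution $\Psi_+$ that is square integrable at $+\infty$.

Every solution that is square integrable at $+\infty$ tends to zero there, because $L$ is bounded. Since Wronskians are constant, $\Psi_+$ is unique up to a factor. In the same way we obtain a solution $\Psi_-$ at $-\infty$. By \eqref{weyl}, the numbers $\Psi_\pm^*J\Psi_\pm$ are nonzero and have opposite signs at every point.

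Now $N\Psi_\pm$ are solutions with the same integrability as $\Psi_\pm$. So $\Psi_\pm$ are independent eigenvectors of $N$. As $N$ is nonzero and trace-free, its eigenvalues are nonzero and it has no other eigendirection. The coordinate axes are null for $J$, so they are not eigendirections. This proves the claim.

\medskip

By Hadamard's theorem, an even entire function of exponential type that does not vanish at $0$ is a constant times the product of the factors $1-k^2/z^2$ over its pairs of zeros $\pm z$. We apply this to $G_{11}$ and $G_{22}$, which have finitely many real zeros by \eqref{asym}. By the claim, $N_{21}$ and $N_{12}$ are polynomials at each point of the bed.

Again by \eqref{asym}, these polynomials have a common degree $2n$ that does not depend on the point, and for a suitable $c_0$ their leading coefficients are $i/g$ and $ig$. The equation $N_{21}'=2ikN_{11}/g$ then shows that $N_{11}$ is a polynomial of degree less than $2n$. By analytic continuation from the bed, we have in all of $\Sigma$
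\begin{equation}\label{poly}
N=\sum_{j=0}^{2n}N_j\,k^j,\qquad N_{2n}=iE,\qquad N_{2l-1}=\alpha_lD,\qquad N_0=icJ,
\end{equation}
where the $\alpha_l$ are scalar functions and $c=\lambda/c_0$.

The next two steps prove that $n\le1$. In them we may assume that $n\ge1$.

\medskip
\noindent{\bf Step 3: a compact family of solutions.}
\medskip

Let $\cV$ be the set of trace-free matrix polynomials $N$ of degree $2n$ with odd diagonal entries, even off-diagonal entries, and $\det N=\cR$. Each $N\in\cV$ determines numbers $g\ne0$ and $\alpha_l$ through $N_{2n}=iE$ and $N_{2l-1}=\alpha_lD$. So it also determines $e^{i\theta}=g/|g|$, $S$ and $H$.

For a Laurent polynomial $A$ in $k$, let $A_+$ be the sum of its terms of strictly positive degree, and let $A_-=A-A_+$. For $1\le l\le n$ define
$$V_l=(k^{1-2l}N)_+,\qquad X_l(N)=[V_l,N]=[N,(k^{1-2l}N)_-].$$
The two expressions for $X_l$ show that it is a polynomial vector field whose flow preserves $\cV$. Note that $V_n=L$.

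If $[A,B]=0$, then $([A_+,B]-[B_+,A])_+=[A_+,B_+]$. Therefore
\begin{equation}\label{zero}
X_l(V_m)-X_m(V_l)=[V_l,V_m],
\end{equation}
and by the Jacobi identity the fields $X_l$ commute.

Fix $l$, write $V=V_l$, and use a dot for the derivative along the flow of $X_l$ in real time. The coefficient of $k^{2n}$ gives $\dot N_{2n}=[N_{2n},N_{2l-1}]$. Hence
\begin{equation}\label{gdot}
\dot g=-2\alpha_l\,g,\qquad \dot S=SN_{2l-1}+N_{2l-1}^*S .
\end{equation}
Put $Z=HN+N^\dagger H$ and $Y=\dot H+HV+V^\dagger H$. From \eqref{gdot} and $\dot N=[V,N]$ we obtain
$$Y=(k^{1-2l}Z)_+,\qquad \dot Z=YN+N^\dagger Y-ZV-V^\dagger Z .$$
This is a homogeneous linear equation for $Z$. So the flow preserves the condition $Z=0$, and under that condition
\begin{equation}\label{Y}
\dot H+HV+V^\dagger H=0 .
\end{equation}
The condition $JN+N^\dagger J=0$ says that all the coefficients of $N$ lie in a real Lie algebra. So it is preserved too, and it implies $JV+V^\dagger J=0$.

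Now let $\cF$ be the set of bounded $C^1$ maps $N:\Sigma\to\cV$, holomorphic in the interior, such that:
\begin{enumerate}
\item[(a)] $N'=X_n(N)$;
\item[(b)] $Z=0$ on the surface, while $JN+N^\dagger J=0$ and $g>0$ on the bed;
\item[(c)] the matrix $M$ constructed from $g$ as in Step 1 equals $\phi N$.
\end{enumerate}
Here $\phi$ is the fixed function of Step 2. Condition (c) makes sense because (a), (b) and \eqref{Y} with $l=n$ imply \eqref{cons}. The map $N$ of Step 2 belongs to $\cF$.

\emph{The family $\cF$ is compact.} For $0\le k\le\lambda/2$ the eigenvalues of $H$ lie in $[\lambda/2,3\lambda/2]$. On the surface, $H^{1/2}NH^{-1/2}$ is then skew-Hermitian and trace-free, so its norm is $\sqrt{\cR(k)}$. Hence the coefficients of $N$ are bounded on the surface in terms of $\lambda$ and $\cR$ alone.

By (b), each entry of these coefficients is real or purely imaginary on the bed. So it extends by Schwarz reflection to a bounded holomorphic function on $\{0\le y\le2d\}$. By the maximum principle, the bound on the surface holds in all of $\Sigma$. Then (a) gives equicontinuity. Conditions (a)--(c) pass to locally uniform limits, and compactness follows.

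\emph{The family $\cF$ is invariant.} Let $N\in\cF$. Since $N$ is bounded, for small real $t$ we can apply the time $t$ flow of $X_l$ to all the values $N(w)$. We get a bounded holomorphic map $N^t$. It satisfies (a) because the flows commute, and (b) by the discussion above.

By \eqref{zero}, there is a fundamental matrix $\Phi(w,t,k)$ with $\Phi'=L\Phi$ and $\dot\Phi=V\Phi$. For this choice, $G$ and $G_0$ do not depend on $t$, by \eqref{Y} and $JV+V^\dagger J=0$. Thus $\Phi^{-1}M\Phi$ does not depend on $t$. Neither does $\Phi^{-1}N\Phi$. So (c) persists, and $N^t\in\cF$.

\medskip
\noindent{\bf Step 4: a symmetric member of $\cF$, and the bound $n\le1$.}
\medskip

In this step $N$ denotes an element of $\cF$ that maximizes $g(id)$. By the invariance of $\cF$ and \eqref{gdot}, all the $\alpha_l$ vanish at $id$. So $N(id,k)$ is off-diagonal and even in $k$.

The map $w\mapsto N(w,-k)$ solves $N'=-X_n(N)$. By uniqueness for this equation, $g(id+x)=g(id-x)$ for real $x$. Since $g$ is real on the bed, it follows that $g(w)=\overline{g(-\bar w)}$ in $\Sigma$. Hence $g>0$ on the segment $[0,id]$.

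At $w=id$ we have $N_{12}N_{21}=-\cR$. By the claim in Step 2, all the $2n$ zeros of $N_{21}$ are therefore real. By (c) and \eqref{MG}, the even function $G_{11}=-i\phi N_{21}$ has at least $n$ positive zeros, counted with multiplicity. Here we use that $G_{11}(0)=\lambda\neq0$.

We now count these zeros directly. Along $w=i(d-t)$ the system is real:
$$\Psi_t=kE\Psi,\qquad \Psi|_{t=0}=(1,0)^t .$$
For $k,t>0$ both components of $\Psi$ are positive. The functions $P=\Psi_2/(k\Psi_1)$ and $Q=k\Psi_2/\Psi_1$ vanish at $t=0$ and satisfy
$$P_t=\frac1g-k^2gP^2,\qquad Q_t=\frac{k^2}g-gQ^2 .$$
Differentiating these equations in $k$, we see that $\partial_kP<0$ and $\partial_kQ>0$ for $t>0$. At $t=d$ we have $S=J$, and so
$$G_{11}=\lambda(\Psi_1^2+\Psi_2^2)-2k\Psi_1\Psi_2=k\,\Psi_1\Psi_2\left(\lambda P+\frac\lambda Q-2\right).$$
The last factor has negative derivative in $k$. Thus $G_{11}$ has at most one positive zero, and this zero is simple. We conclude that $n\le1$.

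\medskip
\noindent{\bf Step 5: integration.}
\medskip

We return to the original solution and to its polynomial \eqref{poly}. If $n=0$, then $E=cJ$, and so $g=1$ and $\tau=0$.

If $n=1$, the equation $N'=[L,N]$ gives $f'=-2\alpha_1$ and $\alpha_1'=-c\,(g-1/g)$. Therefore
$$f''=4c\sinh f .$$
On the bed, $N_{21}=i(c+k^2/g)$ has only real zeros, so $c<0$. As $f$ is real on the bed, it either vanishes identically, or is periodic there with a positive maximum.

In the second case, translate $w$ so that the maximum is attained at $id$. Define $r\in(0,1)$ and $\beta>0$ by $f(id)=-\log r$ and $\beta^2r=-c$. Comparing with \eqref{pend}, and using uniqueness for the initial value problem, we get
$$g=\frac1r\dn^2\big(\beta(w-id),\sqrt{1-r^2}\,\big).$$
Since $g$ has no zeros or poles in $\Sigma$, we have $\beta d<K(r)$. Finally, Lemma \ref{modelF} gives \eqref{disp}. So $\tau$ is a model solution.
\end{proof}

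\section{Uniqueness of capillary waves and bubbles}\label{sappl}

We can now answer the question that opens the paper, for flows as in Definition \ref{defwave}.

\begin{corollary}\label{waves}
Up to a rigid motion, every steady capillary wave is a uniform flow with a flat surface, a Crapper wave, or a Kinnersley wave.
\end{corollary}

\begin{proof}
By Subsection \ref{hydro}, the wave gives a bounded solution of $(P)$ or $(F)$ with $b>0$. In the second case we apply Theorem \ref{finite}.

In the first case, $\gamma=0$ in Lemma \ref{herg}. If $a\le0$, then $\tau_y\ge be^{-\sup\tau}$ on $\R$, contrary to Lemma \ref{herg}(iii). So $a>0$, and by Theorem \ref{deep} $\tau$ is a bounded model solution. Hence it is constant, or it corresponds to \eqref{crap}.
\end{proof}

\begin{remark}
Theorems \ref{deep} and \ref{finite} do not use the injectivity of $z(w)$, so they also cover overlapping flows. They do not cover sheets with two free surfaces, for which further branches of waves have been found numerically \cite{BlVa}.
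\end{remark}

Next, the solutions of Bryan and Vogelius \cite{BrVo} are the only nonzero ones.

\begin{corollary}\label{disk}
Let $\mu>0$, and let $u\in C^1(\overline\D)$ be a nonzero harmonic function with $\partial_\nu u=\mu\sinh u$ on $\partial\D$. Then
$$u(\zeta)=2\log\left|\frac{1-p\,\zeta^n}{1+p\,\zeta^n}\right|,\qquad |p|^2=\frac{n-\mu}{n+\mu},$$
for some integer $n>\mu$ and some $p\in\C$.
\end{corollary}

\begin{proof}
The function $\tau(w)=u(e^{iw})$ is a bounded nonzero solution of $(P)$ with $a=b=\mu/2$. By Theorem \ref{deep} it corresponds to \eqref{crap}, up to a translation. Since it has period $2\pi$, the number $\kappa$ is an integer.
\end{proof}

By a \emph{steady bubble} we mean a smooth Jordan curve, together with an incompressible irrotational flow outside it that is smooth up to the curve and tangent to it, tends to zero at infinity, has circulation $\Gamma\ne0$, and satisfies \eqref{bern}. If the curve encloses the area $\pi R^2$, its \emph{Weber number} is $\We=\Gamma^2/(4\pi^2TR)$.

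\begin{corollary}\label{bubbles}
Up to a similarity, a non-circular steady bubble is one of the bubbles of Wegmann and Crowdy, that is, the image of the unit circle under
\begin{equation}\label{wc}
F(\xi)=\xi-\frac{4nq}{(n-1)^2}\,\frac{\xi}{\xi^n-q},\qquad 0<|q|<\frac{n-1}{n+1},
\end{equation}
where $n\ge2$ is an integer and $q$ is real. It satisfies $\We>3$, and the constant $3$ cannot be increased.
\end{corollary}

\begin{proof}
After a dilation, the fluid region is the image of $\{|\xi|>1\}$ under a conformal map $F$ with $F'(\infty)=1$. The stream function is $\pm\frac{\Gamma}{2\pi}\log|\xi|$. Put $\xi=e^{-iw}$ and $g=-i\xi F'(\xi)$. Then $\tau=y+\log|F'|$ is bounded from below and $2\pi$-periodic. It solves $(P)$ with $\gamma=1$ and $b=\Gamma^2/(8\pi^2T)$. Thus $\We=2b/R$, and this quotient is not affected by dilations.

Suppose first that $a=0$. In Lemma \ref{linear}, $\Psi_1$ is then constant and $\Psi_2$ is $2\pi$-periodic. As a function of $\zeta=1/\xi$, the derivative of $\Psi_2$ is a constant multiple of $1/F'$. So $\Psi_2$ is a finite Blaschke product without critical points, that is, a M\"obius transformation. This gives $F'=(1-p/\xi)^2$. Since $F'$ has no residue, $p=0$, and the bubble is a circle.

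Now let $a\ne0$, and apply Theorem \ref{deep}. Type (i) gives a circle. In types (ii) and (iii) we have $p\ne q$, by \eqref{pq} and \eqref{pq2}. So periodicity excludes type (iii), and in type (ii) it forces $\kappa$ to be an integer $n$.

Put $\sigma=m_1q/(1-q^2)=-m_2p/(1-p^2)$. Then $m_1-m_2=1$ and \eqref{pq} become
$$\sigma\,\frac{(p+q)(1-pq)}{pq}=1,\qquad \sigma\,\frac{(p-q)(1-pq)}{pq}=n .$$
Hence $q=-mp$, where $m=(n-1)/(n+1)$. Since $q\neq0$, we have $n\ge2$. Integrating $F'=(\xi^n-p)^2/(\xi^n-q)^2$ gives \eqref{wc}.

It remains to estimate the Weber number. Let $u=p^2\in(0,1)$. The normalization of $F$ gives $\rho=(1-p^2)/(1-q^2)$. From $b=\rho m_1$ and the area formula we get
$$\beta:=\frac{2b}3=\frac{n+1}{3}\,\frac{1-u}{1+mu},\qquad
R^2=1-\frac{16n^2q^2}{(n-1)^4}\sum_{j\ge1}(jn-1)\,q^{2j-2}.$$
Since $jn-1\ge j(n-1)$, it follows that $R^2\le1-A(u)$, where
$$A(u)=\frac{16\,n^2u}{(n-1)(n+1)^2(1-m^2u)^2}.$$
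So it suffices to show that $\beta^2+A(u)>1$.

For $n=2,3$ we use $\beta^2\ge2\beta-1$ and $(1-u)/(1+mu)\ge1-(1+m)u$. If $n=2$, this gives $\beta^2\ge1-\frac83u$, while $A(u)\ge\frac{64}9u$. If $n=3$, it gives $\beta^2\ge\frac53-4u$, while $A(u)\ge\frac92u$. The inequality holds in both cases.

For $n\ge4$, either $\beta>1$, or $u\ge u_0:=(n-2)(n+1)/(n^2+5n-2)$. In the latter case
$$A(u)\ge A(u_0)=\frac{4(n-2)(n+1)(n^2+5n-2)}{(n-1)(5n-1)^2}>1,$$
because the numerator exceeds the denominator by $4n^4-9n^3-n^2-43n+17>0$. This proves that $\We>3$.

Finally, for $n=2$ and small $q$ the map \eqref{wc} is injective on $\{|\xi|\geq1\}$, so it defines a steady bubble by Lemma \ref{modelP}. Its Weber number tends to $3$ as $q\to0$.
\end{proof}

\end{document}
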